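# Birkhoff's retrograde orbit conjecture for all mass ratios

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the planar circular restricted three-body problem with any mass ratio and any energy below the first critical value. We prove that every Birkhoff retrograde orbit, around either primary, bounds a disk-like global surface of section. The proof constructs an angle that increases along the regularized flow. It uses neither holomorphic curves nor computer assistance, and it includes Hill's lunar problem. Combined with a criterion of Liu and Salomão, it also gives finite energy foliations slightly above the critical value for every mass ratio.

## 1. Results

For $0<\mu<1$ and $q,p\in\mathbb C$, let
$$H_\mu=\tfrac12|p+iq|^2-\frac{\mu}{|q-1+\mu|}-\frac{1-\mu}{|q+\mu|}-\tfrac12|q|^2 ,$$
and let $L_1(\mu)$ be its first critical value. For $E<L_1(\mu)$, the level $H_\mu^{-1}(E)$ has one component around each primary. After regularizing collisions, each is diffeomorphic to $\mathbb RP^3$.

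A *Birkhoff retrograde orbit* is a periodic orbit that is symmetric about the axis of the primaries and projects to a simple closed curve going counterclockwise around the primary. Birkhoff [B] constructed such orbits by shooting; see [LS1, Theorem 1.5] for the range $E\le L_1(\mu)$. His conjecture [B, p. 328], in its modern formulation [FK, LS2], says that the retrograde orbit bounds a disk-like global surface of section. This means a *2-disk* (an immersed disk with embedded interior whose boundary covers the orbit twice) whose interior is transverse to the flow and is met by every other orbit in forward and backward time.

**Previous results.** Perturbative sections go back to Poincaré, Birkhoff, Conley [C] and McGehee [M]. Albers, Fish, Frauenfelder, Hofer and van Koert [AFFHK] and Hryniewicz and Salomão [HS] treated a sufficiently light primary at fixed energy. Joung and van Koert [JK] gave a computer-assisted proof around the heavier primary for $-E\in[2.1,\,2.1+10^{-6}]$. For the whole subcritical energy range, the best results I know are due to Liu and Salomão. They cover:

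- $\mu$ sufficiently close to $1/2$ [LS1];
- Hill's lunar problem [LS2];
- $\mu$ sufficiently close to $0$ or $1$ [LS3].

These three papers prove dynamical convexity and apply holomorphic curve theory [HWZ, HS]. They also construct foliations above the critical value for the same masses. We remove the restriction on the masses.

**Theorem A.** *Let $0<\mu<1$ and $E<L_1(\mu)$. In the regularized component around either primary, every Birkhoff retrograde orbit is the binding of a rational open book whose pages are 2-disks and global surfaces of section, with bounded return time. The same holds in Hill's lunar problem below its critical value.*

**Theorem B.** *For every $0<\mu<1$ and every sufficiently small $E-L_1(\mu)>0$, the regularized component $\mathbb RP^3\#\mathbb RP^3$ has a $3$–$2$–$3$ finite energy foliation in the sense of [LS1]. Its binding consists of two retrograde orbits and the Lyapunov orbit. Each of its two chambers contains infinitely many periodic orbits and infinitely many homoclinic orbits to the Lyapunov orbit.*

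The proof of Theorem A is self-contained. Theorem B also uses a criterion from the preprint [LS1], stated in Section 7. We do not prove dynamical convexity, and we do not extend the statements of [LS1–LS3] on annulus-like sections.

**Method.** In suitable Levi-Civita coordinates $(z,w)$, put $\Phi=w-iz$. We show that:

1. $-\arg\Phi$ increases wherever $|\Phi|\ge1/4$ (Section 4);
2. every Birkhoff retrograde orbit lies in $|\Phi|<1/4$ (Section 5);
3. the corresponding angle centred on that orbit increases wherever $|\Phi|\le1/2$ (Section 6).

We then patch the two angles. Obtaining sections from an increasing angle is classical; see [F], and [MK] for an explicit angle in the spatial problem. All decimals below are exact rational numbers.

## 2. Normalization

Put the chosen primary, of mass $m_0$, at $0$ and the other primary at $1$. Write $q=x+iy=re^{i\varphi}$. Measure length in units of $\delta$ and time in units of $k$, where $k^2=\delta^3/m_0$, and set $b=(1-m_0)k^2$. Then $k^2=b+\delta^3$, and the equation of motion is
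$$\ddot q=2ik\dot q+\nabla\Omega,\qquad \Omega=\frac1r+\frac{k^2r^2}{2}+T,$$
$$T=\frac b{\delta^2}\Big(\frac1{|1-\delta q|}-1-\delta x\Big)=b\sum_{j\ge2}\delta^{j-2}r^jP_j(\cos\varphi).$$
Here $P_j$ is the Legendre polynomial.

We allow $E\le L_1(\mu)$. The energy $\frac12|\dot q|^2-\Omega$ is then a fixed negative multiple of $\delta$. So there is a unique $\delta>0$ for which
$$\tfrac12|\dot q|^2-\Omega=-\tfrac12+k. \tag{1}$$
Hill's problem, rescaled to satisfy (1), is the case $\delta=0$, $b=k^2$. Formulas containing $1/\delta$ are then read as limits.

Write $T(r,0)$ for the value on the positive $x$-axis, and similarly for other functions. The Lagrange point lies at the minimum $r_1$ of the convex function $\Omega(r,0)$ on $(0,1/\delta)$. The energy assumption says $2\Omega(r_1,0)\le1-2k$.

**Lemma 1.** *We have $r_1\ge3$, $k\le1/8$ and $\delta\le1/4$. The number $\varepsilon=b/(1-3\delta)$ satisfies*
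$$k^2+2\varepsilon\le\frac{(1-2k)^3}{27},\qquad \varepsilon\le \frac k{10},\qquad k+6\varepsilon\le0.128 .$$

*Proof.* Put $d=\delta r_1$ and $\kappa=k^2r_1^3\ge d^3$. The critical point equation is $1=\kappa+br_1^3(2-d)/(1-d)^2$. It gives
$$(1-2k)r_1\ge2r_1\Omega(r_1,0)=3-(1-\kappa)\frac d{2-d}.$$
If $r_1<3$, it follows that $(1-\kappa)d/(2-d)>2\sqrt{\kappa/3}$.

- For $d\le1/3$, the bound $b\le k^2$ gives $\kappa\ge4/19$. The left side is then at most $1/5$, and the right side exceeds $1/2$.
- For $d\ge1/3$, the left side is at most $d(1-d^3)/(2-d)\le2d/3$, and the right side is at least $2d/3$.

Hence $r_1\ge3$.

The inequality $2/r+cr^2\ge3c^{1/3}$, applied to $2\Omega(r_1,0)$, gives $27\big(k^2+2b/(1-d)\big)\le(1-2k)^3$. This yields $k\le1/8$, $\delta\le1/4$ and the first displayed bound. That bound in turn gives
$$k+6\varepsilon\le\tfrac19+\tfrac k3-\tfrac53k^2\le\tfrac19+\tfrac1{60}<0.128 .$$
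So $\varepsilon\le k/10$ if $k\ge0.08$. If $k\le0.08$, put $c=\sqrt{k/10}$. Then $3c^2\delta-\delta^3\le2c^3$ and $k^2+2c^3\le c^2$, so $b=k^2-\delta^3\le c^2(1-3\delta)$. ∎

In particular $\varepsilon\le0.008$. We repeatedly use the consequence
$$c_1k+c_2\varepsilon\le\max\{0.128c_1,\ 0.08c_1+0.008c_2\}\qquad(c_1,c_2\ge0). \tag{2}$$

Write $q=z^2$ and $z=se^{i\psi}$, so that $r=s^2$. Put $V(z)=rT(z^2)$, and write $\nabla V=e^{i\psi}(V_s+iV_\perp)$. Thus $V_\perp=2sT_\varphi$.

**Lemma 2.** *For $r\le r_1$,*
$$|T|\le T(r,0),\qquad |\nabla T|\le T_r(r,0)\le(r_1^{-3}-k^2)r,\qquad |T_\varphi|\le\frac{\sqrt3\,r^2}{2r_1^3}.$$
*Moreover,*
$$|T|\le\varepsilon r^2\quad(r\le3),\qquad |\nabla T|\le2\varepsilon r\quad(r\le2),$$
$$\sqrt{V_s^2+2V_\perp^2}\le6\varepsilon s^5\quad(r\le\tfrac94),\qquad \|\nabla^2V\|\le30\varepsilon s^4\quad(r\le1.6).$$

*Proof.* The addition theorem for Legendre functions gives
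$$P_j(\cos\varphi)^2+\frac2{j(j+1)}\big(\partial_\varphi P_j(\cos\varphi)\big)^2\le1 .$$
The first line follows by termwise estimation, since $T_r(r,0)/r$ increases and $\Omega_r(r_1,0)=0$.

For $|T|$, $|\nabla T|$ and $\sqrt{V_s^2+2V_\perp^2}$, termwise estimation gives $br^2$, $br$ and $bs^5$ times power series in $\delta r$. Their coefficients are $1$, $j$ and $2j+2$, for $j\ge2$.

The Fourier coefficients of $P_j(\cos\varphi)$ are nonnegative and sum to one. So $s^{2j+2}P_j(\cos2\psi)$ is a convex combination of monomials in $z,\bar z$. Hence $\|\nabla^2V\|$ is at most $bs^4$ times the series with coefficients $(2j+2)(2j+1)$.

In these four series, successive coefficients have ratios at most $1$, $3/2$, $4/3$ and $28/15$. Compare with the geometric series of ratio $3\delta$. ∎

## 3. The regularized flow

Put
$$p=\dot q-ikq,\qquad w=\bar zp,\qquad L=\operatorname{Im}(\bar qp)=\operatorname{Im}(\bar zw).$$
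Then $\dot p=ikp-q/r^3+\nabla T$ and $\dot\varphi=L/r^2+k$. A prime denotes differentiation in the regularized time $u$, where $dt=2r\,du$. On the level (1),
$$|w|^2=2-r+2kr(1-L)+2V,$$
$$z'=w+ikrz,\qquad w'=-z+ikrw+R,\qquad R:=2k(1-L)z+\nabla V .$$
The energy relation can also be written as
$$|z'|^2=W:=2-(1-2k)r+k^2r^3+2V .$$
Let $S$ be the part of this level with $r\le r_1$. The regularized component is $S/\{\pm1\}$.

Put $W_0(r)=W(r,0)$. It is strictly convex, and $\partial_rW_0(r_1)=W_0(r_1)/r_1\le0$. By Lemma 2,
$$W\le W_0,\qquad W_r\le\partial_rW_0<0\quad(r<r_1). \tag{3}$$
So $S$ is a star-shaped three-sphere in the coordinates $(z,z')$. It is smooth below the critical energy. It reaches $r=r_1$ only at the critical energy, and only at Lagrange points.

Define
$$\Phi=w-iz,\qquad B=w+iz,\qquad a=|\Phi|,\qquad \sigma=\arg B .$$
Then
$$\Phi'=-i(1-kr)\Phi+R,\qquad \omega:=\sigma'=1+kr+\operatorname{Im}(R/B), \tag{4}$$
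$$a^2=2(1-L)(1+kr)+2V,\qquad |B|^2=a^2+4L, \tag{5}$$
$$(1+kr)(|B|^2-4)=4V-(1-kr)a^2. \tag{6}$$
We also write $w=e^{i\psi}(\xi+i\eta)$ and $Z=s-\eta$. Thus $L=s\eta$ and $\Phi=e^{i\psi}(\xi-iZ)$.

**Lemma 3.** *The following hold on $S$.*

1. *If $L\ge0$, then $r<3$. If $L>0$, then $\omega>0$.*
2. *If $r\le3$, then $L\le1.01$ and $s\le1.005+Z/2$.*
3. *If $a\le1/2$, then $s\le1.255$ and $|B|\ge1.9$.*
4. *If $a\le1/4$, then $s\le1.13$, $|B|\ge1.96$, $|1-L|\le0.048$, $|R|\le0.1$ and $\omega\ge1$.*

*Proof.* We begin with part 2. Put $v=|B|/2$, so that $a\ge2(s-v)$. By (6),
$$v^2-1+0.6(s-v)_+^2\le0.008s^6\qquad\text{if }v\ge1 .$$
The left side increases with $v$. On the other hand,
$$0.008s^6<0.01+0.6(s-1.005)_+^2\qquad(0\le s\le\sqrt3).$$
To see this, let $h=s-1.005\ge0$. Then $0.008s^6\le0.00825+0.0493h+Ch^2$, with $C=0.18$ for $h\le1/4$ and $C=0.33$ otherwise. Hence $v^2<1.01$. Part 2 follows from $L\le v^2$ and $2s-Z=s+\eta\le2v$.

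For part 1, $L\ge0$ implies $2/r-1+2k+2T(r,0)\ge0$. This convex function is negative at $r_1$. At $r=3$ it is at most $-1/3+2k+18\varepsilon<0$. So $r<3$. If $L>0$, then $|B|>s$, and Lemma 2 gives $|\nabla V|\le sr^2/9$. Therefore $|R/B|\le2k+r^2/9<1+kr$.

If $a\le1/2$, then either $L\ge0$ or $s<Z\le1/2$. So part 2 applies and gives the bounds on $s$. Equations (5) and (6) give
$$|1-L|\le a^2/2+\varepsilon s^6,\qquad |B|^2\ge4-a^2-4\varepsilon s^6 .$$
For $a\le1/4$ we obtain $|R|\le0.109k+11.1\varepsilon<0.1$. Also $s\ge(|B|-a)/2\ge0.85$, so $|R|\le0.096ks+0.6ks^5\le kr$. Thus $\omega\ge1$. ∎

**Lemma 4.** *We have $|a'|\le0.075$ for $0<a\le1/4$, and $|a'|\le0.3a$ for $1/4\le a\le1/2$.*

*Proof.* By (4), $aa'=2k(1-L)s\xi+\xi V_s-ZV_\perp$. Put $v=|Z|/a$ and $\bar s=1.005+va/2\ge s$. Lemma 2 and the Cauchy–Schwarz inequality give
$$|a'|\le F(a,v):=k(a^2+0.016\bar s^6)\bar s+6\varepsilon\bar s^5\sqrt{1-v^2/2}.$$
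For $0\le v\le1$, the function $\bar s^5\sqrt{1-v^2/2}$ is less than $1.37$ when $a=1/4$, and less than $2.22$ when $a=1/2$. (Its logarithm is concave; use the tangent lines at $v=0.78$ and $v=1$, respectively.) Thus
$$F(\tfrac14,v)\le0.109k+8.22\varepsilon<0.075,\qquad F(\tfrac12,v)\le0.4k+13.4\varepsilon<0.15 .$$
The lemma follows because $F$ is increasing and convex in $a$. ∎

## 4. The outer angle

**Proposition 5.** *The angle $\theta_0=-\arg\Phi$ satisfies $\theta_0'>0$ at every point of $S$ with $a\ge1/4$, other than a Lagrange point.*

*Proof.* **Case $r\le9/4$.** Put $\varrho=(1-2k)r\in[3r/4,r]$. By Lemmas 1 and 2,
$$W_0\le2-\varrho+\varrho^3/27=(3-\varrho)^2(6+\varrho)/27. \tag{7}$$
In particular $W\le2-r/2$, so $rW\le2$. Since $\Phi=z'-i(1+kr)z$,
$$sa\le\sqrt2+(1+kr)r\le4.3 .$$
Next, $s\le\min\{1.5,\,1.005+a/2\}$ implies $s^5\le7.7a$. By convexity, it suffices to check this at $a=0.25$ and $a=0.99$. By (5),
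$$|R|\le ksa^2+(6+2kr)\varepsilon s^5\le(4.3k+51\varepsilon)a .$$
Now (4) and (2) give $\theta_0'\ge1-6.6k-51\varepsilon>0$.

**Case $r\ge9/4$.** Put $\chi=\eta+krs$ and $G=-sW_r$. Then
$$\xi^2+\chi^2=W,\qquad Z=(1+kr)s-\chi,\qquad G=(1-2k-3k^2r^2)s-V_s .$$
Substituting in (4),
$$\begin{aligned}a^2\theta_0'&=(1-kr)(\xi^2+Z^2)-\xi V_\perp-Z\big(2k(1-L)s+V_s\big)\\&=(1-kr)\xi^2+Z\big(G-(1-3kr)\chi\big)-\xi V_\perp .\end{aligned} \tag{8}$$

We first bound $G$ from below. Let $r_0\in[r,r_1]$ be the zero of $W_0$. Since $\partial_r^3W_0\ge0$, the function $(\partial_rW_0)^2-2W_0\partial_r^2W_0$ decreases on $[0,r_0]$. It is nonnegative at $r_0$. So $\sqrt{W_0}$ is concave, and $(\partial_rW_0)^2/W_0$ is nondecreasing.

At $r=9/4$ we have $\varrho\ge27/16$, and Lemmas 1 and 2 give $-\partial_rW_0\ge(1-2k)(1-\varrho^2/9)$. By (7), at that radius
$$\frac{(\partial_rW_0)^2}{W_0}\ge\frac9{16}\cdot\frac{(3+\varrho)^2}{3(6+\varrho)}>0.53 .$$
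Together with (3), this proves $G\ge\sqrt{0.53\,rW}$ for all $r\ge9/4$.

The present case occurs only if $W_0(9/4)\ge0$. Since $\varepsilon\le k/10$, this forces $6.78k+11.4k^2\ge1/4$, so $k>1/30$. Also $kr\le r_1^{-1/2}\le1/\sqrt3$. Hence $(1-3kr)^2\le0.601$.

By (7), $\sqrt W\le\sqrt{W_0(9/4)}\le0.701$. Therefore $Z\ge1.075s-0.701\ge0.6s$. With $\bar r=\min\{r,3\}$, Lemma 2 gives $|V_\perp|\le\sqrt3\,s\bar r^2/27$. So
$$(1-3kr)^2+V_\perp^2/Z^2\le0.601+0.0115\bar r^4<0.53\bar r .$$
The last inequality follows by convexity from its values at $9/4$ and $3$.

If $W>0$, Cauchy–Schwarz now shows that (8) is positive. If $W=0$, then (8) equals $ZG$, which is positive for $r<r_1$ by (3). ∎

## 5. Retrograde orbits are nearly circular

Fix a Birkhoff retrograde orbit. Its upper half is an arc $q(t)$, $0\le t\le\tau$, from the positive to the negative $x$-axis. It has $y>0$ in between and $\dot x=0$ at both ends.

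Put $\rho=|1-\delta q|$. Direct differentiation gives
$$T_x=\frac b\delta\Big(\frac{1-\delta x}{\rho^3}-1\Big),\qquad \dot L=-fy,\qquad f:=\frac b\delta(\rho^{-3}-1).$$
The function $f$ has the sign of $X:=x-\delta r^2/2$.

**Lemma 6.** *$L>0$ along the orbit.*

*Proof.* We use Birkhoff's quantity $\dot x+2ky$, whose derivative is $\Omega_x$. For $x>0$ we have $T_x\le T_x(x,0)$, so Lemma 2 gives $\Omega_x\le x(r_1^{-3}-r^{-3})<0$. Let $t_*$ be the first zero of $x$. Then $\dot x<-2ky$ on $(0,t_*]$.

The function $L$ decreases where $X>0$ and increases where $X<0$. Also $X(0)>0\ge X(t_*)$. So the minimum of $L$ on $[0,t_*]$ occurs at a positive time with $X=0$ and $\dot X\le0$. Using $2x=\delta r^2$ at that time,
$$(2-\delta x)(x\dot y-y\dot x)=-y(\dot X+\dot x)>2ky^2=(2-\delta x)kr^2 .$$
Thus $L=x\dot y-y\dot x-kr^2>0$ on $[0,t_*]$.

After $t_*$, as long as $L>0$ we have $\dot\varphi>0$, hence $x\le0$ and $\dot L\ge0$. So $L$ stays positive. ∎

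We now use the Laplace–Runge–Lenz vector $A=A_x+iA_y=-iLp-q/r$. Put
$$g=2/r-|p|^2=1-2k(1-L)-2T .$$
Then
$$Ae^{-i\varphi}=\frac{L^2}r-1-iL\dot r,\qquad |A|^2=1-L^2g,\qquad A=-\tfrac12(w^2+gz^2). \tag{9}$$
Where $L>0$, Lemma 3 gives
$$r<3,\qquad L\le1.01,\qquad 2bLr\le0.0485,\qquad g\ge1-2k-18\varepsilon\ge0.69 .$$

**Lemma 7.** *Suppose $L>0$, $\dot r=0$ and $|A|\ge1/9$. Then $\ddot r$ is nonzero and has the sign of $e_r:=L^2/r-1$.*

*Proof.* We have $|e_r|=|A|$ and $r^2\ddot r=e_r+r^2T_r$. For $r\le1.8$, $r^2|T_r|\le2\varepsilon r^3<1/9$. For $1.8\le r\le3$, use $e_r=|w|^2-1$ to get
$$e_r+r^2|T_r|\le1-(1-2k)r+(2\varepsilon+\tfrac1{27})r^3 .$$
The right side is convex, and by (2) it is negative at both endpoints. ∎

Define
$$Y=A_y/L+2by .$$
This function vanishes at $t=0$ and $t=\tau$.

**Lemma 8.** *Suppose $L>0$, $Y=0$ and $|A_x|\ge1/9$. Then $A_x\dot Y>0$.*

*Proof.* The substitution $(q,p,\delta)\mapsto(-q,-p,-\delta)$ preserves $r,L,T$ and reverses $A,Y$. So in this proof we allow either sign of $\delta$, and we assume $e:=A_x\ge1/9$. Put
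$$c=\cos\varphi,\qquad m=\frac{r\sin^2\varphi}{L^2},\qquad \beta=3|\delta|\in[0,\tfrac34].$$
Then $b=(1-\beta)\varepsilon$ and $k+2b\ge(12-2\beta)\varepsilon$.

The equations of motion give
$$\frac d{dt}\frac AL=ik\frac AL-i\nabla T+e^{i\varphi}\frac{\dot L}{L^2},\qquad \dot y=\frac{e+c}L+kx .$$
Therefore
$$L\dot Y=(k+2b)e-Q,\qquad Q:=LT_x+Lfm-2bc(1+kLr).$$
It suffices to prove
$$Q/\varepsilon<(12-2\beta)e. \tag{10}$$

*Position.* Since $A_y=-2bLy$, equation (9) gives $e<1$ and
$$L^2/r=1+ec-2bLr\sin^2\varphi. \tag{11}$$
Hence
$$L\sqrt g\,|y|\le\sqrt{1-e^2}\,|y|\le r+ex=L^2+2bLy^2 .$$
This gives $|y|\le1.154/\sqrt{0.69}$. So at any zero of $Y$ with $L>0$, whatever the value of $e$,
$$y^2\le2,\qquad |A_y|\le0.023. \tag{12}$$

*Force.* Put $n=1-\delta x$ and $b_1=b|\delta|/(1-2|\delta|)\le\frac\beta3(1-\frac\beta3)\varepsilon$. If $\delta\ge0$, use $\rho\ge n$ and expand $n^{-2}$ and $n^{-3}$:
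$$\begin{aligned}&T_x\le2bx+3b_1x^2,&&f\le3bx+6b_1x^2&&(0\le x\le1.2),\\&T_x\le2bx+3b\delta x^2,&&f\le0&&(x\le0).\end{aligned} \tag{13}$$
If $\delta<0$, then
$$T_x\le2bx+2b|\delta|y^2\quad(x\ge-1),\qquad f\le3bx_++\tfrac32b|\delta|y^2\quad(\text{all }x). \tag{14}$$
For the first bound, $n\ge3/4$ gives $(1+\delta^2y^2/n^2)^{3/4}\le1+\delta^2y^2/n$, and so
$$n\rho^{-3}\ge(n+\delta^2y^2)^{-2}\ge3-2(n+\delta^2y^2).$$
The second follows from $1-\rho^{-3}\le3(\rho-1)$. For either sign of $\delta$, we also have $T_{xx}=b(2n^2-\delta^2y^2)\rho^{-5}>0$ when $|\delta q|\le3/4$.

*Case $c\ge0$.* Equation (11) first gives $r\le1.073$, and then $L^2/r\ge0.982+c/9$. Consequently
$$r\le1.04,\qquad Lr\le1.05,\qquad m\le1.02\sin^2\varphi,\qquad 2c(Lr-1)\le0.02 .$$
Apply (13) or (14), with $c\sin^2\varphi\le0.385$ and $c^2(3+6\sin^2\varphi)\le3.5$. This gives $Q\le1.26b+3.9b_1$. Thus
$$Q/\varepsilon\le1.26(1-\beta)+1.3\beta(1-\beta/3)<(12-2\beta)/9 .$$
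The last inequality holds because the difference is a quadratic with negative discriminant.

*Case $c\le0$.* Equation (11) gives $r\ge L^2$. It also gives $m\le2.22$, since $1+ec\ge\frac12\sin^2\varphi$. Take any $x_*\in[\max\{x,-1\},0]$. Then $T_x(x,y)\le T_x(x_*,y)$, and (12)–(14) give
$$Q\le2b|c|(1+kLr)+2bLx_*+1.01\,b|\delta|(4+3m).$$
If $e\ge1/4$, take $x_*=0$. Checking the discriminant again,
$$Q/\varepsilon\le(1-\beta)(2.76+3.6\beta)<(12-2\beta)/4 .$$
If $e\le1/4$, then $L^2/r\ge0.7$. So $m\le1.43$, $r\le1.46$ and $g\le1.037$. By (9) and (12), $L\ge0.95$, and hence $r\ge0.9$. Taking $x_*=0.9c$ gives
$$Q/\varepsilon\le(1-\beta)(0.66+2.8\beta)<1.07<(12-2\beta)/9 .$$
This proves (10) in all cases. ∎

**Proposition 9.** *Every Birkhoff retrograde orbit lies in $\{a<1/4\}$. Its double cover lifts to a closed orbit $\gamma\subset S$ on which $\sigma:\gamma\to\mathbb R/2\pi\mathbb Z$ is a diffeomorphism.*

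*Proof.* **Step 1: $|A|\le0.114$ at some point.** Suppose not. By (12), every zero of $Y$ has $|A_x|>1/9$. By Lemma 8, these zeros are simple.

Let $\varsigma$ be the sign of $A_x(0)$, and let $t_1\le\tau$ be the first positive zero of $Y$. Then $\varsigma Y>0$ on $(0,t_1)$ and $\varsigma A_x(t_1)<0$.

By Lemma 7, $\varsigma\dot r>0$ for small $t>0$. On the other hand, $\varsigma\dot r<0$ just before $t_1$:

- if $t_1<\tau$, then $L\dot r=(A_x+2bLx)\sin\varphi$ at $t_1$;
- if $t_1=\tau$, then $e_r=-A_x$ there, and Lemma 7 applies.

So some $t_2\in(0,t_1)$ has $\dot r=0$ and $\varsigma\ddot r\le0$. Lemma 7 gives $\varsigma e_r(t_2)<-1/9$. But then $LY=(e_r+2bLr)\sin\varphi$ has sign $-\varsigma$ at $t_2$. This is a contradiction.

**Step 2: $a\le0.131$ at that point.** By (9), $r\le1.01^2/0.886<1.152$. So $|T|\le0.0107$ and $g\le1.024$. It follows that $L\ge0.98$ and $|1-g|/2\le0.0132$. Since $\Phi B=w^2+z^2$ and $|B|\ge2\sqrt L$,
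$$0.989\,a\le\tfrac12|\Phi B|\le|A|+\tfrac12|1-g|\,r\le0.1293 .$$

**Step 3: the whole orbit.** Since $\eta>0$, the angle $\sigma-\psi=\arg(\xi+i(s+\eta))$ stays in $(0,\pi)$. It equals $\pi/2$ at both ends of the upper half. So $\sigma$ changes by exactly $\pi/2$ on that half, and $\omega>0$ by Lemma 3. This proves the statement about $\sigma$.

By Lemmas 3 and 4, $|da/d\sigma|\le0.075$ while $0<a\le1/4$. Hence on the upper half
$$a\le0.131+0.075\cdot\pi/2<1/4 .$$
The lower half follows by symmetry. ∎

## 6. The inner angle

Let $\alpha(\sigma)$ be the value of $\Phi$ at the point of $\gamma$ with angle $\sigma$. On $\{a\le1/2\}$ define
$$\Delta=\Phi-\alpha(\sigma),\qquad \theta_1=-\arg\Delta .$$

**Proposition 10.** *The function $\Delta$ vanishes exactly on $\gamma$, and $(\sigma,\Delta)$ are coordinates near $\gamma$. On $\{a\le1/2\}\setminus\gamma$ we have $\theta_1'\ge0.29$.*

*Proof.* Use subscript 1 for a point with $a\le1/2$, and subscript 2 for the point of $\gamma$ with the same $\sigma$. In this proof only, $r_1$ denotes the radius of the first point. Write $[F]=F_1-F_2$ and $D=|[\Phi]|=|\Delta|$.

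We have $s_1\le1.255$ and $s_2\le1.13$. Integrate Lemma 2 along the segment from $z_2$ to $z_1$, on which $|z|\le1.13+0.125v$ for $0\le v\le1$. This gives
$$|[V]|\le14.7\varepsilon|[z]|,\qquad |[\nabla V]|\le61.1\varepsilon|[z]|,\qquad |[r]|\le2.385|[z]| .$$
Put $\Lambda=[V]+k(1-L_2)[r]$, so that $|\Lambda|\le0.132|[z]|$. Subtracting the identities (5) at the two points,
$$(1+kr_1)[L]=\Lambda-\tfrac12[a^2],\qquad (1+kr_1)\big[|B|^2\big]=4\Lambda-(1-kr_1)[a^2].$$
Here $|[a^2]|\le0.75D$ and $2|[z]|\le D+|[B]|$. Since $B_1$ and $B_2$ have the same argument,
$$3.86\,|[B]|\le0.75D+0.264\,(D+|[B]|).$$
It follows that
$$|[B]|\le0.29D,\qquad |[z]|\le0.65D,\qquad |[r]|\le1.56D,\qquad |[L]|\le0.461D .$$
So the distance between the two points is at most a constant times $D$. Together with $\sigma'>0$ on $\gamma$, this proves the first sentence of the proposition.

Next, $[R]=2k\big((1-L_2)[z]-[L]z_1\big)+[\nabla V]$. With (4) and Lemma 3, this gives
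$$|[R]|\le(1.22k+39.8\varepsilon)D,\qquad |[\omega]|\le(1.56k+0.008)D+|[R]|/1.9 .$$
Also $|d\alpha/d\sigma|=|\Phi_2'|/\omega_2\le0.35$. By (4),
$$\Delta'=-i(1-kr_1)\Delta+ik[r]\Phi_2+[R]-[\omega]\,\frac{d\alpha}{d\sigma}.$$
Therefore
$$\theta_1'\ge1-1.58k-0.39k-\frac{|[R]|+0.35|[\omega]|}D\ge0.997-4k-48\varepsilon\ge0.29,$$
where the last step uses (2). ∎

## 7. Proofs of the theorems

### Patching the angles

On the shell $1/4\le a\le1/2$ we have $|\alpha|<a$. So $\theta_0-\theta_1$ has the real-valued representative
$$\vartheta=\operatorname{Arg}(1-\alpha/\Phi)\in(-\pi/2,\pi/2).$$
Put $h=0.8\log(4a)$, and define a circle-valued function on $S\setminus\gamma$ by
$$\theta=\begin{cases}\theta_1,&a\le1/4,\\ \theta_1+\max\{-h,\min\{h,\vartheta\}\},&1/4\le a\le1/2,\\ \theta_0,&a\ge1/2.\end{cases}$$
At $a=1/4$ we have $h=0$. At $a=1/2$ we have $|\vartheta|\le\pi/6<0.8\log2$. So $\theta$ is continuous and locally Lipschitz.

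On the shell, $\theta$ equals one of $\theta_0$, $\theta_1+h$, $\theta_1-h$ at each point. The first has positive derivative by Proposition 5. For the other two, Lemma 4 and Proposition 10 give
$$(\theta_1\pm h)'\ge0.29-0.8\cdot0.3>0 .$$
Thus **$\theta$ strictly increases along every nonconstant orbit in $S\setminus\gamma$.** This holds at the critical energy as well. Since $\alpha(\sigma+\pi)=-\alpha(\sigma)$, we also have $\theta(-z,-w)=\theta(z,w)+\pi$.

### Proof of Theorem A

Below the critical energy, compactness gives a constant $c_0>0$ with $\theta'\ge2c_0$ almost everywhere. The function $\theta$ is smooth outside the compact shell.

Mollify $\theta$ in flow boxes covering the shell, and patch with a partition of unity, equivariantly under $\pm1$. Mollification preserves the lower bound on $\theta'$. The patching error in $\theta'$ tends to zero with the uniform approximation error. We obtain a smooth function, still called $\theta$, with $\theta'\ge c_0$ and with $\theta=-\arg\Delta$ near $\gamma$.

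Hence $\theta$ defines an open book of $S$ with binding $\gamma$. Its pages are transverse to the flow. Every orbit other than $\gamma$ meets each page within time $2\pi/c_0$, both forward and backward.

It remains to identify the pages. Since $\dot\varphi>0$, the orbit $\gamma$ projects to a simple closed curve in the $z$-plane, inside the Hill disk. The velocity circles over this curve form a Heegaard torus of $S$. They are meridians of the outer solid torus, because they collapse over the zero-velocity curve. The orbit $\gamma$ meets each of these circles once, so it is unknotted.

The map $\theta$ has degree $\pm1$ on a meridian of $\gamma$. It therefore induces an isomorphism from $\pi_1(S\setminus\gamma)\cong\mathbb Z$ to $\pi_1(S^1)$. By the homotopy sequence of the fibration, the pages are connected and simply connected. So they are disks.

The antipodal map exchanges the pages with angles $\theta$ and $\theta+\pi$. So $2\theta$ defines a rational open book of $S/\{\pm1\}$, whose pages are 2-disks for the retrograde orbit. ∎

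### Proof of Theorem B

We use the following result.

> **Criterion** ([LS1, Theorem 1.9]). Fix $0<\mu<1$. In each of the two regularized components at $E=L_1(\mu)$, let $P$ be the retrograde orbit obtained by shooting in [LS1, Theorem 1.5]. Suppose that $P^2$ has Conley–Zehnder index at least $3$. Suppose also that no contractible periodic orbit in the complement of $P$ has rotation number $1$ and linking number $0$ with $P$. Then the conclusions of Theorem B hold for this $\mu$.

The orbit $P$ is a Birkhoff retrograde orbit, so our construction applies to its lift $\gamma$.

The symplectic form is a positive multiple of
$$d\operatorname{Re}B\wedge d\operatorname{Im}B-d\operatorname{Re}\Phi\wedge d\operatorname{Im}\Phi .$$
The first term vanishes on the sections $\sigma=\text{const}$. So $\theta_1$ is a positively oriented angle around $\gamma$, and the degree of $\theta$ on a loop is its linking number with $\gamma$. Since $\theta$ increases along orbits, every other nonconstant periodic orbit in $S$ links positively with $\gamma$. This verifies the second hypothesis.

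The framing $\theta_1=\text{const}$ is the Seifert framing of $\gamma$. By Proposition 10, the linearized flow has positive rotation number in this framing. The orbit $P$ has self-linking number $-1/2$ [LS1, §1.3], so $\gamma$ has self-linking number $-1$. Passing to the global trivialization of the contact structure therefore adds $1$ to the rotation number. So the rotation number of $P^2$ exceeds $1$, which is equivalent to Conley–Zehnder index at least $3$. ∎
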